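\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\La}{\Lambda}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\SO}{\mathrm{SO}(2)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{center}
{\bf\LARGE Breaking of rotational symmetry in\\[1mm]
two-dimensional Gibbsian point processes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the existence of the two-dimensional solid phase for a class of
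radial pair potentials of finite range. At low temperature and suitable
activity there is a continuum of extremal Gibbs measures which are
translation-invariant and have long-range orientational order. The class
contains hard discs with a short-range attractive well, and purely repulsive
harmonic and Hertzian discs with a hard core. The ensemble is the ordinary
grand canonical one, so all defects are allowed.\\

Key words: Gibbsian point processes, orientational order, phase transition,
dislocations, geometric rigidity, Knothe map, multiscale analysis.
\end{abstract}

\section{Introduction}

Planar particle systems with short-range forces do not break translational
symmetry. J.~Fr\"ohlich and C.-E.~Pfister proved this for smooth potentials
\cite{FP}, and T.~Richthammer for singular and hard-core potentials \cite{Ri}.
For rotations the opposite is expected. N.~D.~Mermin observed in 1968 that a
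harmonic net keeps its orientation over arbitrary distances \cite{M}. The
theory of two-dimensional melting (\cite{KT}, \cite{NH}) predicts the same for
a system of interacting particles at low temperature, because its dislocations
should then be bound in neutral groups.

The ground states of suitable potentials are known to be triangular
(C.~Radin \cite{Ra}, F.~Theil \cite{Th}). At positive temperature, orientational
order was proved by F.~Merkl and S.~Rolles \cite{MR}, by M.~Heydenreich, Merkl
and Rolles \cite{HMR} and by A.~Ga\'al \cite{Ga}, in models whose
configurations are deformations of a given lattice without dislocations.
S.~Aumann \cite{Au} admits dislocations, but with a penalty that grows with the
volume. In three dimensions, linearised models with dislocations were treated
in \cite{BCHMR} and by A.~Giuliani and Theil \cite{GT}, who pose the planar
question as an open problem. Continuum phase transitions of other kinds are
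known for Kac interactions (\cite{LMP}, \cite{HJLP}) and for radial potentials
with slowly decaying tails \cite{OA}.\\

Here we prove orientational order for identical point particles with a radial
pair potential of finite range, with no restriction on the configurations.
Richthammer's theorem applies to these potentials, so it has no analogue for
rotations. We need the potential to be smooth near the lattice spacing. Pure
hard discs are therefore not covered; see \cite{GJ} for the state of that
problem.

We remove neutral groups of defects scale by scale, in the spirit of
Fr\"ohlich and T.~Spencer \cite{FS} and of T.~Ba{\l}aban's large field
operation \cite{Ba}. No duality is available, and a dislocation changes the
graph on which the elastic field lives. The main difficulty is thus to compare
the free energies of anharmonic crystals on different graphs, with an error
smaller than the logarithmic energy of a dislocation. We do this by localising
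M.~Talagrand's transport argument \cite{Ta} to the balls of a Whitney cover.
We also use the rigidity theorem of G.~Friesecke, R.~James and S.~M\"uller
\cite{FJM}, as in \cite{HMR}. Making the elastic energy convex by adding a
determinant is an idea of Friesecke and Theil \cite{FT}.\\

Section \ref{result} states the result and Section \ref{setting} gives the
setting. The lemmas of these two sections are proved in Section \ref{pf1}.
Section \ref{main} contains the main steps of the proof, and Section \ref{pf2}
the proofs of the lemmas used there.

\section{Result}\label{result}

Particles $x,x'\in\R^2=\mathbb C$ interact through $\beta U(|x-x'|)$, and the
activity is $z$. We always assume that, for some $0<r_0<r_1<\sqrt2\,r_0$,
\begin{equation}\label{U}
\begin{gathered}
U=\infty\text{ on }[0,r_0],\qquad U=0\text{ on }[r_1,\infty),\\
U\text{ is continuous and bounded below on }(r_0,\infty).
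\end{gathered}
\end{equation}
The simplest case is that of soft repulsive discs.

\begin{thm}\label{soft}
Let $U(r)=(r_1-r)_+^m$ for $r>r_0$, where $m\ge2$. For every large $\beta$ there
is an interval of activities at which some Gibbs measure is not
rotation-invariant.
\end{thm}

The general condition concerns a function of one variable.

\begin{defi}
$U$ is crystallising with spacing $\ell\in(r_0,r_1)$ and pressure $p>0$ if
\[
U_p(r):=U(r)+p\int_0^r\big(\tfrac43\ell^2-s^2\big)_+^{1/2}ds
\]
is $C^2$ near $\ell$, $U_p''(\ell)>0$, and
$\inf_{|r-\ell|\ge\epsilon}U_p(r)>U_p(\ell)$ for every $\epsilon>0$. We then set
$\mu_0:=3U(\ell)+\frac{\sqrt3}2p\ell^2$.
\end{defi}

\begin{lem}\label{examples}
In the following cases $U$ is crystallising, with $p=-\sqrt3\,U'(\ell)/\ell$.
\begin{enumerate}
\item[(a)] $U$ is $C^2$ near some $r_*\in(r_0,r_1)$, $U''(r_*)>0$,
$\inf_{|r-r_*|\ge\epsilon}U(r)>U(r_*)$ for all $\epsilon>0$, and $\ell<r_*$ is
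close to $r_*$.
\item[(b)] $U$ is as in Theorem \ref{soft} and
$\max(r_0,\frac{\sqrt3}2r_1)<\ell<r_1$.
\end{enumerate}
\end{lem}

Let $\psi(v):=(v/|v|)^6\,1_{\{0<|v|<r_1\}}$. The bond order parameter of a
configuration $X$ in a bounded set $\La$ of positive area is
\[
\Psi_\La(X):=\frac{\sqrt3\,\ell^2}{12|\La|}\sum_{x\in X\cap\La}\ \sum_{x'\in X}\psi(x'-x).
\]
For a triangular lattice of spacing $\ell$, its modulus tends to $1$ in large
squares.

\begin{thm}\label{thm}
Let $U$ be crystallising and $0<\epsilon<1$. If $\beta$ is large enough and
$|\log z-\beta\mu_0|\le\log\beta$, then there are a number $m\ge1-\epsilon$ and
an extremal, translation-invariant Gibbs measure $\mu$ such that, for all $\La$,
\[
\int\Psi_\La\,d\mu=m\qquad\text{and}\qquad
\lim_{|x|\to\infty}\int\Psi_\La\overline{\Psi_{\La+x}}\,d\mu=m^2.
\]
The rotations of $\mu$ by angles in $[0,\pi/3)$ are mutually singular Gibbs
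measures.
\end{thm}

Theorem \ref{soft} follows from this and Lemma \ref{examples}. As the Gibbs
measure is unique at small activity \cite{Ru}, these systems have a phase
transition.

\section{Setting}\label{setting}

\subsection{Conventions and periodic boundary conditions}

We rescale so that $\ell=1$, and write $L:=\log\beta$ and
$z=\kappa e^{\beta\mu_0}$ with $|\log\kappa|\le2L$. Constants $c,C>0$ depend only
on $U$ and $p$. We always take $\beta$ large, and $o(1)$ refers to
$\beta\to\infty$, uniformly in all other variables.

\begin{lem}\label{limit}
Suppose that the grand canonical distributions on a sequence of flat tori $\TT$,
with injectivity radii tending to infinity, satisfy $\EE|\Psi_\TT|^2\ge m_0^2$,
where $m_0>0$. Then the conclusion of Theorem \ref{thm} holds with some
$m\ge m_0$.
\end{lem}

\subsection{Elastic energy}

A triangle $t$ with sides $s_1,s_2,s_3$ has the enthalpy
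\[
e(t):=\tfrac12\textstyle\sum_iU(s_i)+p\,|t|-\tfrac12\mu_0 .
\]
It is \emph{regular} if it is positively oriented and all $|s_i-1|\le\theta_0$,
for a small constant $\theta_0$. We identify a matrix $F$ with the image under
$F$ of the unit equilateral triangle, and $e^{i\theta}$ with a rotation matrix.

\begin{lem}\label{ext}
For small $\theta_0$ there is a function $w$ on $2\times2$ matrices, with bounded
and uniformly continuous second derivative, such that $w=e$ on regular
triangles, $w(e^{i\theta}F)=w(F)=w(Fe^{i\pi/3})$, and
\begin{gather}
c\dist^2(F,\SO)\le w(F)\le C\dist^2(F,\SO),\label{coer}\\
D^2w(F)[G,G]\ge c|G|^2-c_0\det G\label{conv}
\end{gather}
for all $F,G$ and some constant $c_0$.
\end{lem}

The determinant of a periodic or compactly supported gradient integrates to
zero. So \eqref{conv} makes the total energy uniformly convex.

\subsection{Complexes}

A \emph{complex} is an oriented simplicial triangulation $\T$ of the torus,
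together with a set $S_0$ of \emph{marks} containing all vertices whose degree is
not six. Degrees are bounded by a large constant. The vertex set is $V$, the
graph distance is $d$, and balls are denoted by $B(a,r)$. Every triangle is
regarded as equilateral with side $1$.

A \emph{placement} is a continuous map $x:\T\to\TT$ of degree one which is affine
on each triangle. It need not be injective. The positions of the vertices are
local coordinates, and they define the measure $dx$. We write $\int^*$ for the
sum over complexes, with weight $1/|\mathrm{Aut}|$, combined with integration
over placements. Equivalently, we label the vertices and divide by $|V|!$.

For a complex number $\omega$ of modulus one let $O(x)$ be the sum of
$\mathrm{Re}\,(\omega\psi(v))$ over the edge vectors $v$ of $x$. For a particle
configuration, $O$ is the same sum over all pairs. All estimates will be uniform
in $\omega$.

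\begin{lem}\label{base}
There is a real function $\Theta_0$ of complex and placement such that
$W_0^s:=\kappa^{|V|}\exp(sO-\beta\sum_tw(\nabla x_t))\,\Theta_0$ has the following
properties.
\begin{enumerate}
\item[(a)] On a large torus, $\EE e^{sO}=\int^*W_0^s\big/\int^*W_0^0$ for the grand
canonical distribution and all $s\in\mathbb C$.
\item[(b)] $\Theta_0$ is a product over the groups into which $S_0$ splits when
marks at distance at most $C$ are joined. Each factor is a fixed function of a
bounded neighbourhood of its group and of $x$ there, invariant under rigid
motions.
\item[(c)] $|\Theta_0|\le\exp\big(-c\beta|S_0|
+(1-c_1)\beta\sum_{t\cap S_0\ne\emptyset}w(\nabla x_t)\big)$ for a constant
$c_1>0$.
\end{enumerate}
\end{lem}

The weight $W_0^0$ can be negative. In exchange, $x$ is unconstrained away from
the marks.

\subsection{Some inequalities}

We use three known results.

\emph{Rigidity} \cite{FJM}. If $\Omega$ is a bounded connected Lipschitz domain
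and $y\in H^1(\Omega,\R^2)$, then
$\int_\Omega|\nabla y-e^{i\theta}|^2\le C_\Omega\int_\Omega\dist^2(\nabla y,\SO)$
for some $\theta$. The constant $C_\Omega$ is invariant under dilations.

\emph{Brascamp--Lieb inequality} \cite{BL}. For a probability density $e^{-H}$
with $D^2H\ge A>0$ we have $\Var f\le\EE\langle\nabla f,A^{-1}\nabla f\rangle$.

\emph{Counting maps} \cite{BC}. Up to isomorphism there are at most $C^v$
triangulations of the torus with $v$ vertices, and at most $C^v$ connected simple
graphs with $v$ vertices that embed in the torus.

Part (a) of the next lemma is the basic step of \cite{Ta}. Part (b) is a version
of the Pr\'ekopa--Leindler inequality for four functions, cf.\ \cite{CM}. We write
$\Ent$ for the differential entropy $-\int f\log f$.

\begin{lem}\label{transport}
(a) Let $Y$ have the density $e^{-H}$ on $\R$, where $H''$ lies between two
positive constants. Let $T$ be increasing, and let $T(Y)$ have finite entropy and
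variance. Then $\EE[H'(Y)(T(Y)-Y)]\ge\Ent T(Y)-\Ent Y$.

(b) Let $\ph\in[0,1]^n$, and let $f_1,\dots,f_4\ge0$ be measurable on $\R^n$ with
\[
f_1(x)f_2(y)\le f_3((1-\ph)x+\ph y)\,f_4(\ph x+(1-\ph)y),
\]
where products are taken coordinatewise. Then
$\int f_1\int f_2\le\int f_3\int f_4$.
\end{lem}

\section{Proof of the lemmas from Sections \ref{result} and \ref{setting}}\label{pf1}

\subsection{Examples: Lemma \ref{examples}}

The choice of $p$ gives $U_p'(\ell)=0$. In case (a), $p\downarrow0$ as
$\ell\uparrow r_*$. Hence $U_p\to U$ uniformly, and in $C^2$ near $r_*$, which
gives the claim. In case (b) the ratio $(r_1-r)^{m-1}(\frac43\ell^2-r^2)^{-1/2}$
has negative logarithmic derivative on $(r_0,r_1)$, because
$\frac43\ell^2-r^2>r(r_1-r)$. So $U_p'$ has a simple zero at $\ell$ and no other
zero in $(r_0,r_1)$. It is negative before $\ell$ and nonnegative after it.

\subsection{Infinite volume: Lemma \ref{limit}}

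$\Psi_\TT$ is the average of the translates of $\Psi_\La$, so
$\EE|\Psi_\La|^2\ge m_0^2$. By \eqref{U}, the distributions in a fixed window have
uniformly bounded densities with respect to the Poisson process. A subsequence
therefore converges on all bounded local functions. The limit is a
translation-invariant Gibbs measure, as $U$ has finite range.

By the ergodic theorem, $\Psi_\La$ converges along growing squares to a tail
measurable $\Psi_\infty$ with $\EE|\Psi_\infty|^2\ge m_0^2$. In some component
$\mu$ of the extremal decomposition \cite{Ge}, $\Psi_\infty$ is a constant $m$ of
modulus at least $m_0$. After a rotation $m>0$. A potential satisfying \eqref{U}
is superstable and lower regular, and all its Gibbs measures are
translation-invariant by Theorem 2 and Lemmas 2 and 4 of \cite{Ri}. Hence
$\int\Psi_\La d\mu=m$, and tail triviality gives the limit of the correlations.
A rotation by $\theta$ multiplies $\Psi_\infty$ by $e^{6i\theta}$, which gives
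singularity.

\subsection{Convex extension: Lemma \ref{ext}}

For $0<\alpha<\pi$ let
\[
g(r,\alpha):=U(r)+\tfrac p2r^2\cot\alpha+\tfrac{2p}3(\alpha-\tfrac\pi3)-\tfrac13\mu_0.
\]
If $\alpha_i$ is the angle opposite to the side $s_i$, then
$|t|=\frac14\sum s_i^2\cot\alpha_i$. Hence
\begin{equation}\label{eg}
e(t)=\tfrac12\textstyle\sum_ig(s_i,\alpha_i),\qquad
\displaystyle\min_{0<\alpha\le\pi/2}g(r,\alpha)=U_p(r)-U_p(1).
\end{equation}
For the second identity, note that the minimum is attained at
$\sin\alpha=\min(1,\frac{\sqrt3}2r)$, differentiate its difference from $U(r)$,
and use $g(1,\frac\pi3)=0$. Thus $e$ vanishes on $\SO$ and grows quadratically
near it.

Write $Fv=F_+v+F_-\bar v$, so that $\det F=|F_+|^2-|F_-|^2$. The symmetries of the
triangle give
\[
e(F)=A(|F_+|-1)^2+B|F_-|^2+e_1(F),
\]
where $A,B>0$ and $e_1$ vanishes on $\SO$ together with two derivatives. For small
$\eta>0$ let $f'$ be a smoothed version of $\max(-\eta r,2(r-1))$ on $[0,\infty)$,
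with $f(1)=0$. Then $f(r)=(r-1)^2$ near $1$, $f>0$ elsewhere, and the Hessian of
$f(|F_+|)$ is at least $-\eta$. Let $\xi$ be a smooth invariant cutoff to a small
neighbourhood of $\SO$, and set
\[
w:=Af(|F_+|)+B|F_-|^2+\xi e_1 .
\]
The Hessian of $\xi e_1$ tends to zero as the neighbourhood shrinks. So
$D^2w[G,G]\ge\frac32B|G_-|^2-\frac12B|G_+|^2$, which is \eqref{conv} with $c_0=B$.
The other properties hold by construction.

\subsection{From particles to complexes: Lemma \ref{base}}

We first fill the voids. For a configuration $X$, call a finite set $G$ of
\emph{ghosts} admissible if each ghost has distance at least $2$ from all other
points of $X\cup G$, and each point of $\TT$ is within distance $6$ of $X\cup G$.
Let $Z(X):=\sum_n\frac1{n!}\int1_{\{G\text{ admissible}\}}d^nG$. Then $Z(X)\ge1$.
Indeed, take a maximal set of points at distance at least $4$ from each other and
from $X$, and move each of them by at most $1$. We insert the factor $1/Z(X)$ and
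integrate over $G$.

The Delaunay triangulation of $X\cup G$ has bounded edges and degrees. If two
particles are closer than $r_1$, the disc having them as a diameter contains no
other point, as $r_1<\sqrt2r_0$. So they form an edge, and its opposite angles are
acute. There are $2|V|$ triangles. Hence the weight of $(X,G)$ is
$e^{\beta p|\TT|}$ times
\[
\kappa^{|V|-|G|}Z(X)^{-1}\exp\Big(-\beta\sum_te(t)-\beta\mu_0|G|\Big).
\]
Let $\B$ be the set of irregular triangles. We claim that
\begin{equation}\label{peierls0}
\textstyle\sum_{t\in\B}e(t)+\mu_0|G|\ge c|\B| .
\end{equation}
Collect the terms of \eqref{eg} by edges. An edge shared with a regular triangle
contributes a nonnegative term. An edge of length $r$ between two triangles of
$\B$ has opposite angles with $\alpha+\alpha'\le\pi$. Then
$\cot\alpha+\cot\alpha'\ge2\cot\frac{\alpha+\alpha'}2$, so it contributes at least
$U_p(r)-U_p(1)$. Every triangle of $\B$ has such an edge with $|r-1|>\theta_0$.
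This proves \eqref{peierls0} if $\mu_0\ge0$. If $\mu_0<0$, note that an edge at a
ghost contributes at least $\frac13|\mu_0|+\frac\pi9p$. There are at least $3|G|$
such edges, because the total number of edges is $3|V|$ and at most $3|X|$ of them
join two particles, by Euler's formula.

Next we describe these configurations locally. Fix a large constant $C_0$ and
consider the components of the $C_0$-neighbourhood of $\B$. Points at distance at
least $2$ from $X$ lie in triangles of $\B$. So $Z(X)$ is a product over the
components, and each factor is determined by the Euclidean triangles and the
ghosts of its component.

Conversely, take a triangulation, a placement and sets $\B,G$. Suppose that each
component is congruent, triangle by triangle, to a component arising as above on
some large torus. Suppose also that all other triangles are regular and all other
vertices have degree six. Then the placement is a local homeomorphism of degree
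one, hence a homeomorphism. Its image is locally Delaunay, hence Delaunay. Minimal
distances and the covering radius can be read off from Delaunay triangles, so the
data come from an admissible pair $(X,G)$.

Finally, for each triangle outside the components we write
$1_{\rm regular}=1-1_{\rm irregular}$ and expand. Let $\B'$ be the set of triangles
for which the second term is chosen, and let $S_0$ be the vertex set of
$\B\cup\B'$. Summing over the at most $C^{|S_0|}$ choices of $(\B,\B',G)$ with
given $S_0$ defines $\Theta_0$, and (a) and (b) hold. Part (c) follows from
\eqref{peierls0}, since $w\le C$ on $\B$ and $w\ge c$ on $\B'$.

\subsection{Transport inequalities: Lemma \ref{transport}}

(a) Integrate by parts and drop the singular part of $dT$. The left side is then at
least $\EE[T'(Y)-1]\ge\EE\log T'(Y)=\Ent T(Y)-\Ent Y$.

(b) By induction and Fubini's theorem it suffices to treat $n=1$, and we may assume
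$\int f_1=\int f_2=1$. Let $x(u),y(u)$ be the quantile functions, and let
$z_3(u),z_4(u)$ be the two arguments on the right. Then $z_3'z_4'\ge x'y'$, so
$f_3(z_3)z_3'\,f_4(z_4)z_4'\ge1$ almost everywhere on $(0,1)$. Now apply the
Cauchy--Schwarz inequality.

\section{Proof of Theorem \ref{thm}: Main steps}\label{main}

\subsection{Basic constants}

Let $\LL$ be the unit triangular lattice, $\La_r$ its ball of radius $r$ (a hexagon),
and $A(r,r')$ the closed annulus between $\La_r$ and $\La_{r'}$. A triangulation
of the plane with all degrees six is isomorphic to $\LL$. We write $\|f\|_A^2$ for
the sum of $|f|^2$ over the vertices or triangles of $A$, with an expectation if
$f$ is random. Set
\[
M:=L^3,\qquad j_0:=\lceil L^2\rceil,\qquad R_j:=1000^j,\qquad n_k:=30R_{k+1}.
\]
Defects will be removed at the scales $R_j$, $j>j_0$. For $k\ge j_0$, a
\emph{complex of level $k$} carries, besides $S_0$, sets $S_j$ of marks of level $j$
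for $j_0<j\le k$. These sets are disjoint, and $S$ is their union. We will define
inductively weights $W_k^s$, spacings $\ell_k$ and functions $\zeta_k^s$.

\subsection{Rings}

Let $j>j_0$ and $R=R_j$. A \emph{$j$-ring} is a subcomplex isomorphic to $A(R,10R)$
with two properties. It contains no mark of level less than $j$. Its inner boundary
bounds, on the other side, a disc all of whose vertices are within distance $3R$ of
that boundary. This disc is the \emph{filling}. A ring together with its filling
has diameter at most $21R$. Two rings are \emph{compatible} if they are disjoint,
fillings included.

A ring is \emph{full} if its filling contains a mark of level less than $j$, and
\emph{empty} otherwise. The filling of an empty ring is $\La_R$, and we identify
the ring with its centre. Let $\RR_j$ be the set of empty $j$-rings. A ring is
\emph{strained} by $x$ if
\begin{equation}\label{strained}
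\min_g\,R^{-2}\|x-g(\ell_{j-1}\,\cdot)\|^2_{A(3R,6R)}>\beta^{-1}L^2\log R,
\end{equation}
where $g$ runs over the orientation-preserving rigid motions.

One group of marks is surrounded by many rings, and we must share it among them.
Extend a full ring $\iota$, with its filling, to a triangulation of the plane by
attaching the exterior of $\La_{10R}$. Let $n(\iota)$ be the number of $j$-rings in
this extension that surround all its marks of level less than $j$. Set
\[
\chi_\iota:=n(\iota)^{-1}\,1\{n(\iota)\ge R^2,\ \iota\text{ is not strained}\}.
\]

\subsection{Renormalised weights}

The inductive hypothesis, which is void for $k=j_0$, is the following.
\begin{quote}
$(I_k)$ For $j_0<j\le k$, $\zeta_j^s$ is a function of $x:\La_{10R_j}\to\R^2$,
invariant under translations of $x$ and rotations of the hexagon. It is holomorphic
in $|s|<10^{-4}R_j^{-2}$, and $|\zeta_j^s|\le R_j^{-M}$. The function $\zeta_j^0$
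is real, invariant under rigid motions and $C^2$. Its first two derivatives have
norm at most $R_j^{5-M}$.
\end{quote}
Write $\zeta_j^s(a)$ for the value on the ring $a\in\RR_j$, and
$v_j(a):=-\log(1+\zeta_j^0(a))$. The Hamiltonian of level $k$ is
\[
H_k(x):=\beta\sum_tw(\nabla x_t)-|V|\log\kappa+\sum_{j_0<j\le k}\ \sum_{a\in\RR_j}v_j(a).
\]
By \eqref{conv} and $(I_k)$, its Hessian $\mathsf B$ satisfies
\begin{equation}\label{hess}
c\beta\|\nabla f\|^2\le\mathsf B[f,f]\le C\beta\|\nabla f\|^2,\qquad
|\mathsf B_{ab}|\le C\beta(1+d(a,b))^{-10}
\end{equation}
on unmarked complexes, and for $f$ supported well inside an unmarked annulus.

For a set $A$ of empty $j$-rings let
$m(A):=\sum_{A'\subset A}(-1)^{|A\setminus A'|}1\{A'\text{ compatible}\}$. This
function factorises over the components of the incompatibility relation, vanishes
if $|A|=1$, and satisfies $|m(A)|\le2^{|A|}$. Let $\mathcal C$ run over the
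compatible families of full $j$-rings, and let $\RR_{\mathcal C}$ consist of the
empty $j$-rings compatible with $\mathcal C$. We define
\begin{align}
\Theta_j^s&:=\sum_{\mathcal C:\,S_j\subset\RR_{\mathcal C}}m(S_j)
\prod_{\iota\in\mathcal C}(-\chi_\iota)
\prod_{a\in S_j}\frac{\zeta_j^s(a)}{1+\zeta_j^s(a)}
\prod_{a\in\RR_j\setminus\RR_{\mathcal C}}\frac1{1+\zeta_j^s(a)},\label{theta}\\
W_k^s&:=W_0^s\prod_{j_0<j\le k}\Big(\Theta_j^s\prod_{a\in\RR_j}(1+\zeta_j^s(a))\Big).\notag
\end{align}
The factor $\Theta_j^s$ will almost cancel the weight of isolated defects inside
unstrained rings, and the factors $1+\zeta_j^s$ put this weight back on the perfect
lattice. Note that $\Theta_j^s$ factorises over groups of marks more than $100R_j$
apart. Each factor depends only on the $50R_j$-neighbourhood of its group.

Now let $R=R_{k+1}$, and consider a $(k+1)$-ring with filling $\gamma$. There are
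finitely many marked fillings, and $\emptyset$ denotes the empty one. Let
$W^{\gamma,s}$ be the product of those factors of $W_k^s$ that involve a vertex of
$\gamma\cup A(R,8R)$. The other factors do not depend on $\gamma$. We set
\begin{equation}\label{zeta}
\zeta_{k+1}^s:=\sum_{\gamma\ne\emptyset}\int\chi\,W^{\gamma,s}\Big/\int W^{\emptyset,s},
\end{equation}
where we integrate over the positions of the vertices of the filling and of
$A(R,8R)$.

It remains to define $\ell_k$. With $n=n_k$ and $\LL_n:=\LL/n\LL$, let
\[
Z_k(\ell):=\int\exp\big(-H_k(\ell\,\mathrm{id}+Y)-\beta|\bar Y|^2\big)\,dY,
\]
where $Y:\LL_n\to\R^2$ and $\bar Y$ is its mean. Let $\ell_k$ maximise
$\log Z_k(\ell)/(2n^2\ell^2)$ on $[\frac12,\frac32]$, and let $\pi_k$ be the
maximum. It is the thermal correction to the pressure. Set $Z_k:=Z_k(\ell_k)$ and
$\TT_k:=\R^2/n_k\ell_k\LL$.

\begin{lem}\label{inv}
Assume $(I_k)$. Then $|\pi_k|\le CL$ and $\beta(\ell_k-1)^2\le CL$. On every large
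torus, $\int^*W_k^s=\int^*W_0^s$ for $|s|<10^{-4}R_k^{-2}$.
\end{lem}

\subsection{Whitney cover and islands}

Assume $(I_k)$ and fix a complex of level $k$. Let $r(a)$ be the largest
$r\le n_k/10$ such that an unmarked copy of $\La_r$ is embedded with centre $a$,
or $0$ if there is none. Let $\rho(a):=\max(1,r(a)/100)$. This function is
$\frac1{100}$-Lipschitz. Fix a maximal set $\Q\subset V$ with
$d(q,q')\ge\min(\rho(q),\rho(q'))$ for $q\ne q'$. The balls $B(q,\rho(q))$ cover
$V$, the balls $B(q,50\rho(q))$ have bounded overlap, and
\[
Q:=|\Q|\quad\text{is comparable to}\quad\textstyle\sum_a\rho(a)^{-2}.
\]
We call $q$ \emph{large} if $\rho(q)\ge10$, and \emph{small} otherwise. The
elastic energy of a placement $y$ is
\[
E(y):=\textstyle\sum_t\dist^2(\nabla y_t,\ell_k\SO),
\]
and $e_q$ denotes the part of this sum in $B(q,50\rho(q))$.

For $j_0<j\le k$, consider an unmarked copy of $A(r,200R_j)$ with $r\le R_j/10$,
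whose inner boundary bounds a disc of diameter at most $R_j/2$. If the set of marks
in this disc is not empty, we call it a \emph{$j$-island}. It is \emph{plain} if
all its marks have level less than $j$. The next lemma says that at each scale a
group of marks is an island, is about to merge with another group, or costs elastic
energy.

\begin{lem}\label{geom}
Let $y$ be a placement in $\TT_k$, $E=E(y)$, and let $N_j$ be the number of
$j$-islands. Then $|V|\le C(n_k^2+E)$ and
\[
Q\le C\Big(1+E+L^2|S|+\sum_jN_j\Big).
\]
If $S\ne\emptyset$, then $N_j=0$ for at most $C(E+|S|)$ values $j\in(j_0,k]$.
\end{lem}

Let $\delta<\frac1{10}$ be a small constant, fixed in Section \ref{secfree}. Cover
each $B(q,10\rho(q))$ by boundedly many balls of radius
$\lfloor\delta\rho(q)\rfloor$, called \emph{blocks}, with overlap bounded
independently of $\delta$. For small $q$ the blocks are single vertices. Fix a lift
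of every block to the universal cover. Lift each placement so that its average over
the first block lies in a fixed fundamental parallelogram. A \emph{cell} consists
of the placements in one homotopy class whose block averages lie in given squares
of a grid of mesh $\beta^{-1/2}$. Cells are convex subsets of $\R^{2|V|}$.

\begin{lem}\label{count}
Consider the triples of a triangulation, a set $S$ and a cell in $\TT_k$ that have a
given value of $Q$ and contain a placement with $E(y)\le E$. Their number, weighted
by $1/|\mathrm{Aut}|$, is at most $n_k^C\beta^{CQ}e^{CE}$.
\end{lem}

\subsection{The weight of defects}

Let $H_k^-$ be $H_k$ with $w$ replaced by $c_1w$ on the triangles that meet $S_0$.
The following lemma is the central estimate. Its error is proportional to $Q$,
however large the balls of the cover are.

\begin{lem}\label{free}
Consider a cell in $\TT_k$, and let $E$ be the infimum of $E(y)$ over it. Take
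$N'$ distinct pairs of a level $j$ and a plain $j$-island, and for each pair a
$j$-ring around the island. Let $\Omega$ be the part of the cell where all these
rings are strained. Then
\[
\int_\Omega e^{-H_k^-}dx\le Z_k\exp\big(-c\beta E-cL^4N'+CLQ\big).
\]
\end{lem}

A complex with a homotopy class of placements in $\TT_k$ is \emph{perfect} if
$S=\emptyset$ and the gradient of the affine placement in this class is within
$n_k^{-1/2}$ of $\ell_k\SO$.

\begin{lem}\label{peierls}
For $|s|<10^{-4}R_k^{-2}$ we have
$\int^*_{\rm not\ perfect}|V|\,|W_k^s|\le R_k^{-4M/3}Z_k$ on $\TT_k$.
\end{lem}

\begin{lem}\label{step}
$(I_k)$ implies $(I_{k+1})$.
\end{lem}

\subsection{Final steps of the proof}

By induction the above lemmas hold for every $k$. Let $n=n_k$, $|h|\le1$ and
$s=h/(3n^2\ell_k^2)$. For particles in $\TT_k$ we have
$sO=h\,\mathrm{Re}(\omega\Psi)$ with $\Psi=\Psi_{\TT_k}$. We use the same formula
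to define $\Psi$ for placements.

On a perfect complex $|V|=(1+o(1))n^2$ and $W_k^0=e^{-H_k}>0$. The Schwarz lemma
gives
\begin{equation}\label{schwarz}
|\zeta_j^s-\zeta_j^0|\le C|s|R_j^{2-M},
\end{equation}
so $W_k^s=W_k^0e^{sO+o(1)}$ there. The complex $\LL_n$ alone contributes at least
$Z_k$ to $\int^*_{\rm perfect}W_k^0$. Let $\EE'$ be the expectation for the
normalised restriction of $W_k^0$ to perfect complexes. Lemmas \ref{base},
\ref{inv} and \ref{peierls} give
\[
\EE\,e^{h\,\mathrm{Re}(\omega\Psi)}=\EE'e^{h\,\mathrm{Re}(\omega\Psi)}+o(1).
\]
Sum this over $\omega=\pm1,\pm i$ and expand in $h$. As $\Psi$ is bounded on both
sides,
\[
\EE|\Psi|^2\ge\EE'|\Psi|^2-Ch^2-o(1)h^{-2}.
\]
On a fixed perfect complex and class, the mean of $\nabla x_t$ is the affine
gradient, by translation invariance. Its variance is at most $C/\beta$, by
\eqref{hess} and the Brascamp--Lieb inequality. Hence $\EE'|\Psi|^2=1-o(1)$. We
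choose $h$ small and then $\beta$ large, and obtain
$\EE|\Psi_{\TT_k}|^2\ge(1-\epsilon)^2$ for all $k$. Lemma \ref{limit} completes the
proof.

\section{Proof of the lemmas from Section \ref{main}}\label{pf2}

\subsection{Invariance of the partition function: Lemma \ref{inv}}

The affine map is a critical point of $H_k$, by translation invariance. So
\eqref{hess} and comparison with Gaussian integrals give
$\log Z_k(\ell)/(2n^2)=-\beta w(\ell\,\mathrm{id})+O(L)$. With \eqref{coer} this
proves the bounds on $\pi_k$ and $\ell_k$.

All sums below converge absolutely. A ring is determined by one directed edge and
$\chi_\iota\le R_j^{-2}$, so the factors of level $j$, expanded and summed in
absolute value, contribute at most $\exp(CR_j^{-2}|V|)$. There are at most $C^{|V|}$
pairs $(\T,S_0)$. Finally $|W_0^0|\le\kappa^{|V|}\exp(-c_1\beta\sum_tw)$, and
$\sum_tw\ge c|V|-C|\TT|$, because
\begin{equation}\label{det}
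\det F\ge c-C\dist^2(F,\SO)\qquad\text{and}\qquad
\textstyle\sum_t\det\nabla x_t=\frac4{\sqrt3}|\TT| .
\end{equation}

For a $j$-ring let $f_\iota:=\zeta_j^s(\iota)$ if it is empty, and
$f_\iota:=-\chi_\iota$ if it is full. M\"obius inversion gives
$\sum_{A'\subset A}m(A')=1\{A\text{ compatible}\}$. Therefore
\[
\sum_{S_j}\Theta_j^s\prod_{a\in\RR_j}(1+\zeta_j^s(a))
=\sum_{\mathcal A}\prod_{\iota\in\mathcal A}f_\iota,
\]
where $\mathcal A$ runs over all compatible families of $j$-rings. Multiply by
$W_{j-1}^s$ and apply $\int^*$. In a term with $\mathcal A\ne\emptyset$,
distinguish a ring $\iota\in\mathcal A$, with weight $1/|\mathcal A|$. Sum over its
filling and integrate as in \eqref{zeta}, keeping everything else fixed. The other
rings of $\mathcal A$ are not affected, and the result is zero by \eqref{zeta}.
Hence $\int^*W_j^s=\int^*W_{j-1}^s$.

\subsection{Geometry of defects: Lemma \ref{geom}}

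Write $n=n_k$. The bound on $|V|$ follows from \eqref{det}. Regard $\T$ as a
piecewise Euclidean surface. Its path metric $d'$ is comparable to $d$ on $V$.

Define a measure $\mathfrak d$ on $\T$ whose density is
$\dist^2(\nabla y,\ell_k\SO)$, plus $(\det\nabla y)_+$ at those points whose image
has at least two positively oriented preimages. As $y$ has degree one, the numbers
$N_\pm$ of positive and negative preimages satisfy $N_+=1+N_-$ almost everywhere.
So $N_+\le2N_-$ where $N_+\ge2$. The area formula gives
\[
\mathfrak d(\T)\le CE+2\int(\det\nabla y)_-\le CE .
\]
We also note that a shortest path of length $r\ge1$, passing through triangles of
total energy $E'$, has an image of length at most
\begin{equation}\label{length}
Cr+C\sqrt{rE'}.
\end{equation}

\emph{Step 1: Nets.} Let $K$ be a large constant. Put $\NN_0:=S$, and let $\NN_j$ be
a maximal subset of $\NN_{j-1}$ with mutual $d'$-distances at least $R_j/K^2$. Every
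mark is within $2R_j/K^2$ of $\NN_j$. Call $o\in\NN_j$ \emph{isolated} if no other
point of $\NN_j$ is within $10KR_j$.

Choose $i$ with $1000^i\ge100K^3$. A point of $\NN_j$ that is not isolated is either
missing from $\NN_{j+i}$, or has a nearby partner that is missing. Points of
$\NN_{j+i}$ have distinct partners. So at most $2(|\NN_j|-|\NN_{j+i}|)$ points are not
isolated, and the sum over $j$ is at most $C|S|$.

Let $j_0<j\le k$, $R=R_j$, and let $o\in\NN_j$ be isolated. Let $B_0\subset B_1\subset B_2$
be the $d'$-balls around $o$ of radii $3R/K^2$, $2KR$ and $4KR$. Call $o$
\emph{clean} if $\mathfrak d(B_2)\le\sqrt R$ and the triangles meeting
$B_2\setminus B_0$ have total energy at most $\eta$, where $\eta=\eta(K)$ is small.
For fixed $j$ the balls $B_2$ are disjoint. A point lies in $B_2\setminus B_0$ for
boundedly many $j$, because its distance from $S$ is then comparable to $R_j$. Hence
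\begin{equation}\label{dirty}
\#\{(j,o):\ j_0<j\le k,\ o\in\NN_j\text{ is not clean}\}\le C(E+|S|).
\end{equation}

\emph{Step 2: A clean point lies in a $j$-island.} On $B_2\setminus B_0$ all degrees
are six and all triangles are mapped almost isometrically. So $y$ is a local
homeomorphism there. Let $r:=R/K$, and use Euclidean coordinates on $\TT_k$ centred
at $y(o)$. By \eqref{length}, $|y|\le r/10$ on $B_0$.

Let $\mathbb A:=\{r/2<|v|<400R\}$. A path in $\mathbb A$ of length at most $10^4R$
can be lifted from any preimage in $B_1$ of its starting point, since the lift can
neither enter $B_0$ nor leave $B_2$. A point of $\mathbb A$ has at most one preimage
in $B_1$. Otherwise we would get two disjoint sheets over an area $cr^2$,
contradicting $\mathfrak d(B_2)\le\sqrt R$.

As $y$ is onto, there is a point at distance $10r$ from $o$. Lift from it a radial
segment of length $r$, directed outwards. We reach a point within $Cr$ of $o$ whose
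image lies in $\mathbb A$ and has modulus at most $Cr$. Lifting paths from there
shows that $y|_{B_1}$ has a continuous inverse on $\mathbb A$. The preimage $\Gamma$
of the circle $|v|=r$ lies within $Cr$ of $o$.

Let $D:=B_1\cap\{|y|<r\}$. From a point of $D\setminus B_0$, the lift of an outward
radial segment reaches $B_0$ or $\Gamma$. So $D$ lies within $Cr$ of $o$, and its
boundary is $\Gamma$. A map of degree one between tori is injective on fundamental
groups, and $y(D)$ lies in a small disc. Hence $D$ is a disc.

Develop the flat annulus over $\mathbb A$ into the plane of $\LL$. This gives a
possibly multivalued map $G$ on $\mathbb A$ with
$\int\dist^2(\nabla G,\ell_k^{-1}\SO)\le C\eta$. Its monodromy is an
orientation-preserving isometry of $\LL$. Apply rigidity and the Poincar\'e
inequality on two overlapping sectors that cover $\mathbb A$. They show that the
monodromy moves the points of a region of size $R$ by at most $C_K\sqrt\eta$ in the
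mean. So it is the identity. (This is where a dislocation pays at every scale.)

Rigidity on $\mathbb A$ now shows that $\nabla G$ is within $C_K\sqrt\eta$ of a
constant in $L^2$. As $\nabla G$ is constant on triangles of area close to
$\sqrt3/4$, the same holds pointwise away from $\partial\mathbb A$. Thus $G$ is
injective there and close to a similarity. We obtain an unmarked copy of
$A(\lceil4r\rceil,200R)$ around a disc of diameter $Cr\le R/2$ which contains $o$.

Distinct clean points give distinct islands. If $S\ne\emptyset$, no $\NN_j$ is empty.
So \eqref{dirty} proves the last claim of the lemma, and
\begin{equation}\label{nets}
\textstyle\sum_{0\le j\le k}|\NN_j|\le C\big(E+L^2|S|+\sum_jN_j\big).
\end{equation}

\emph{Step 3: Volume growth.} Assign each vertex with $d(a,S)\le R_j$ to a
$d$-nearest point of $\NN_j$, breaking ties by a fixed order. Let $T_o$ be the union
of the triangles at the vertices assigned to $o$. Each of these vertices is joined
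to $o$ by a shortest path in $T_o$ of length at most $CR_j$. By \eqref{length},
$y(T_o)$ has area at most $CR_j^2+CR_j\mathfrak d(T_o)$. By \eqref{det} and the
definition of $\mathfrak d$, the area of $T_o$ obeys the same bound. Each triangle
lies in at most three of the sets $T_o$. Hence
\[
\#\{a:d(a,S)\le R_j\}\le CR_j^2|\NN_j|+CR_jE .
\]
Call $a$ \emph{thin} if $1000(r(a)+1)<\min(d(a,S),n)$. The other vertices contribute
at most $C|V|/n^2+C\sum_{j\le k}(|\NN_j|+E/R_j)$ to $\sum_a\rho(a)^{-2}$. By
\eqref{nets} this has the required size.

\emph{Step 4: Thin vertices.} Let $a$ be thin and $r=r(a)+1$. The hexagon $\La_{100r}$
is immersed around $a$, but the immersion is not injective on $\La_r$. Two points
with the same image are related by a lattice isometry that preserves the immersion
on $\La_{50r}$. This isometry is a translation, since a rotation would contradict
local injectivity at its centre. Its length is at most $2r$. All periods have length
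at least $r$, by the definition of $r(a)$, so the immersion has bounded multiplicity
on $\La_{10r}$.

The translation changes the lift of $y$ by a period of $\TT_k$, which is zero or
much longer than $r$. By rigidity, $y$ therefore has energy at least $cr^2$ in
$B(a,10r)$. So $\rho(a)^{-2}$ is at most $Cr^{-4}$ times this energy. A given
triangle lies in such a ball for at most $C4^i$ thin vertices with
$2^i\le r<2^{i+1}$. Thus the thin vertices contribute at most $CE$.

\subsection{Entropy of defects: Lemma \ref{count}}

Call $q,q'$ neighbours if $d(q,q')\le20\max(\rho(q),\rho(q'))$. Contracting the
Voronoi cells of $\Q$ gives a connected toroidal graph of bounded degree, in which
neighbours are at bounded distance. So there are at most $C^Q$ possible graphs of
neighbours. We record this graph, and each $\rho(q)$ rounded up to a power of two
$\tilde\rho(q)$. We also record the integer parts of the $e_q$, for some placement
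$y$ with $E(y)\le E$. There are at most $n_ke^{C(Q+E)}$ possibilities.

In each $B(q,\rho(q))$ choose a base vertex with an outgoing edge, and call the ball
of radius $4\tilde\rho(q)$ around it the \emph{chart} of $q$. The charts cover all
triangles, and only charts of neighbours meet. The chart of a large $q$ is a hexagon,
and the charts of two large neighbours are related by a lattice isometry. For small
$q$ there are boundedly many marked charts and gluings. The charts and gluings
determine $(\T,S)$ together with the base points.

For large $q$ we also record a rigid motion $g_q$ such that $g_q(\ell_k\cdot)$
approximates $y$ on $B(q,50\rho(q))$, up to $C(1+e_q)^{1/2}$ in quadratic mean. We
round its angle to mesh $1/\tilde\rho(q)$ and its translation to mesh $1$. For small
$q$ we record the rounded image of the base vertex.

Now go through a spanning tree of the graph of neighbours. The root has $n_k^C$
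possibilities. For a tree edge $qq'$ there are at most $C\rho(q')^2$ gluings, and
then $C(1+e_q+e_{q'})^2$ values of $g_{q'}$. For any other edge, $g_q$ and $g_{q'}$
leave at most $C(1+e_q+e_{q'})$ gluings. So there are at most
$n_k^Ce^{C(Q+E)}\prod_q\rho(q)^2$ records. By the freedom in the base points, each
$(\T,S)$ has at least $c^Q\prod_q\rho(q)^2/|\mathrm{Aut}|$ records. The products
cancel.

It remains to count cells for fixed $(\T,S)$. By rigidity, the block averages
belonging to $q$ determine those of a neighbour $q'$ up to $C(1+e_q+e_{q'})^{1/2}$.
Thus each tree edge gives at most $(C\beta(1+e_q+e_{q'}))^C$ choices. The periods of
$y$ along the cycles closed by the other edges are determined to the same precision,
and they fix the homotopy class. Multiplying these bounds proves the lemma.

\subsection{Properties of the ideal crystal}\label{secideal}

Let $n=n_k$, and let $Y=Y^\theta$ be the field on $\LL_n$ with density proportional to
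\[
\exp\big(-H_k(\ell_ke^{i\theta}\mathrm{id}+Y)-\beta|\bar Y|^2\big).
\]
Extend $v_j(a)$ to arbitrary matrix fields $F$ on the triangles of its hexagon, by
projecting $F$ orthogonally onto gradients. The first two derivatives of the
extension are at most $R_j^{10-M}$. Let
\[
\mathsf H(F):=\sum_t\big(\beta w(F_t)+\pi_k\det F_t-\tfrac12\log\kappa\big)+\sum_{j,a}v_j(a;F).
\]
The \emph{stress} $\si_t=\si_t^\theta$ is $\partial\mathsf H/\partial F_t$ at
$F=\ell_ke^{i\theta}+\nabla Y$. If $\lambda_a$ is the hat function of $a$, then
$f_a:=\sum_{t\ni a}\si_t\nabla\lambda_a$ equals $\partial H_k/\partial Y_a$. We have
\begin{equation}\label{zero}
\EE\,\mathsf H-\Ent Y=-1,\qquad\EE Y_a=0,\qquad\EE\si_t=0 .
\end{equation}
The first identity is the definition of $\pi_k$. For the last one, the lattice
symmetries show that $\EE\si_t$ is a complex multiple of $e^{i\theta}$ which does not
depend on $t$. Its real part vanishes because $\ell_k$ is an interior maximiser. Its
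imaginary part vanishes because the partition function does not depend on $\theta$.
The Brascamp--Lieb inequality gives
\begin{equation}\label{BL}
\Var\sum_tg_t\cdot\nabla Y_t\le C\beta^{-1}\|g\|^2,\qquad
\Var\sum_tg_t\cdot\si_t\le C\beta\|g\|^2 .
\end{equation}

We generate random fields by \emph{Knothe maps}. The \emph{noise} at a vertex consists
of a time in $[0,1]$, an oriented orthonormal basis of $\R^2$, and two numbers in
$[0,1]$, all uniform and independent. We visit the vertices in the order of their
times. At each vertex we obtain the two coordinates of the field, in the given
basis, by applying their conditional quantile functions to the two numbers. In this
way all $Y^\theta$ are functions of one noise, covariant under the lattice symmetries.

Let $u$ be another field generated in this way, possibly on a different graph. Suppose
that the two noises agree on a common set $B$ of vertices and are otherwise
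independent. Let $s_a$ be the conditional entropy of $u_a$ given the earlier values,
averaged over times and bases. Then $\sum_as_a=\Ent u$. For $Y$ this quantity is
$s_*:=n^{-2}\Ent Y$ at every vertex. We claim that
\begin{equation}\label{knothe}
\EE\big[(f_a+2\beta n^{-2}\bar Y)\cdot(u_a-Y_a)\big]\ge s_a-s_*\qquad(a\in B).
\end{equation}
Indeed, fix one coordinate at $a$, and condition on all times, all bases and all earlier
numbers. This coordinate of $u$ is then an increasing function of that of $Y$.
Averaging the corresponding component of the first factor over the later numbers
gives $H'$, where $e^{-H}$ is the conditional density of this coordinate of $Y$. So
Lemma \ref{transport}(a) applies.

For a function $\ph$ on vertices let $\ph_t$ be its mean over the vertices of $t$, and set
\[
J_t(\ph;\si,g):=\sum_{a\in t}(\ph_t-\ph_a)\,(\si_t\nabla\lambda_a)\cdot g_a .
\]
Then
\begin{equation}\label{parts}
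\sum_t\ph_t\,\si_t\cdot\nabla g_t=\sum_a\ph_a\,f_a\cdot g_a+\sum_tJ_t(\ph;\si,g),\qquad
\EE J_t(\ph;\si^\theta,Y^{\theta'})=0 .
\end{equation}
The second identity holds because translations and rotations act transitively on
the pairs $a\in t$. So $\EE[(\si_t^\theta\nabla\lambda_a)\cdot Y_a^{\theta'}]$ is a
constant.

The next lemma says that the gradient and the stress are almost local functions of
the noise. It is essential that no factor $\log\rho$ appears.

\begin{lem}\label{ideal}
Let $1\le\rho\le n/1000$ and $\La_{20\rho}\subset B\subset\La_{90\rho}$. Let $P$ be the
conditional expectation given the noise in $B$, and $m_\rho$ the average of $Y$ over
$\La_\rho$.
\begin{enumerate}
\item[(a)] $\EE|Pm_\rho|^2\le C/\beta$, and $|\EE[m_\rho\sum_tg_t\cdot\si_t^{\theta'}]|\le C\|g\|$
for $g$ supported in $\La_{90\rho}$.
\item[(b)] $\beta\|\nabla(Y-PY)\|^2_{\La_{11\rho}}+\beta^{-1}\|\si-P\si\|^2_{\La_{11\rho}}\le C$.
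\item[(c)] $\beta\,\EE|\nabla(Y^\theta-Y^{\theta'})_t|^2
+\beta^{-1}\EE|\si_t^\theta-\si_t^{\theta'}|^2\le C|\theta-\theta'|^2$.
\item[(d)] If $\ph$ is $C/\rho$-Lipschitz and $A$ is a set of triangles in $\La_{10\rho}$, then
\[
\Big|\sum_{t\in A}\EE J_t(\ph;P\si^\theta,PY^{\theta'})\Big|\le C .
\]
\end{enumerate}
\end{lem}

\noindent{\bf Proof:} (a) Let $\Phi$ be either a centred function of the noise in $B$ with
variance $1$, or $c\beta^{-1/2}\sum g_t\cdot\si_t^{\theta'}$ with $\|g\|=1$. A sum of
$N^2$ translates of $\Phi$, by vectors at least $200\rho$ apart, has variance at most
$N^2$, by independence or by \eqref{BL}.

Write $m_\rho$ as the sum of the terms $\Delta_i:=m_{2^i\rho}-m_{2^{i+1}\rho}$ and of a
last average at scale $n$. By \eqref{BL} and the Poincar\'e inequality, each term has
variance at most $C/\beta$, and translating $\Delta_i$ by $v$ changes it by at most
$C(|v|/(\beta2^i\rho))^{1/2}$ in $L^2$. Average $\EE[\Phi\Delta_i]$ over $N^2$
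simultaneous translations with $|v|\le CN\rho$. For $N=\lceil2^{i/3}\rceil$ this gives
\[
|\EE[\Phi\Delta_i]|\le C\beta^{-1/2}\big(N^{-1}+(N2^{-i})^{1/2}\big)\le C\beta^{-1/2}2^{-i/3}.
\]
(The translates fit into $\LL_n$ unless $i$ is bounded, and then the estimate is
trivial.) Hence $|\EE[\Phi m_\rho]|\le C\beta^{-1/2}$, which gives both claims.

(b) For $r\le n/1000$, obtain $Y'$ from $Y$ by resampling the noise outside $\La_{8r}$.
Let $D:=Y-Y'$ and $\epsilon(r):=\|\nabla D\|^2_{\La_r}$. Let $\ph$ be a
$C/r$-Lipschitz cutoff, equal to $1$ on $\La_r$ and supported in $\La_{2r}$. Add
\eqref{knothe} for $(Y,Y')$ and for $(Y',Y)$, with weights $\ph_a^2$. The entropies
cancel. The term containing $\bar Y$ is at most $C(r/n)^2\log(n/r)$, by the
decomposition into the $\Delta_i$.

Let $g:=D-(m_r-m_r')$. Since $\sum_a\ph_a^2f_a=\sum_t\si_t\nabla(\ph^2)_t$, replacing $D$
by $g$ costs at most $C$, by \eqref{BL} and the proof of (a). Thus
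$\EE\,\mathsf B[g,\ph^2g]\le C$, where $\mathsf B$ is the Hessian of $H_k$ averaged along
the segment from $Y'$ to $Y$. We use the localisation formula
\[
\mathsf B[g,\ph^2g]=\mathsf B[\ph g,\ph g]
+\tfrac12\sum_{a,b}(\ph_a-\ph_b)^2\,g_a\cdot\mathsf B_{ab}\,g_b .
\]
With \eqref{hess} it gives $\epsilon(r)\le Cr^{-2}\|g\|^2_{\La_{3r}}+C/\beta$. Apply the
Poincar\'e inequality on hexagons of radius $\eta r$. The averages of $g$ over them have
variance at most $C_\eta/\beta$. So
\[
\epsilon(r)\le C\eta^2\|\nabla D\|^2_{\La_{4r}}+C_\eta/\beta\le C\eta^2\epsilon(r/2)+C_\eta/\beta .
\]
In the last step we covered $\La_{4r}$ by hexagons of radius $r/2$, and used that sharing
more noise decreases $\EE|\nabla D_t|^2$. For bounded $r$ we have $\epsilon(r)\le C/\beta$.
For small $\eta$, induction gives this for all $r$. Moreover,
$\|\si-\si'\|^2_{\La_{r/2}}\le C\beta^2\epsilon(r)+C$, as the levels with $40R_j>r$
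contribute at most $r^{-2}$ to each $\si_t$. Covering $\La_{11\rho}$ by such hexagons
with $r=\rho$ proves (b).

(c) Sum \eqref{knothe} over all vertices, for both orders of $Y^\theta$ and $Y^{\theta'}$.
This gives $\EE\sum_t(\si^\theta_t-\si_t^{\theta'})\cdot\nabla(Y^\theta-Y^{\theta'})_t\le0$.
Write $\si^\theta(\cdot)$ for the stress as a function of the field. It is
$C\beta$-Lipschitz in the gradient. With $\omega'=e^{i(\theta'-\theta)}$, rotation
invariance gives $\si^{\theta'}(Y)=\omega'\si^\theta(Y/\omega')$. By \eqref{zero} and
\eqref{BL},
\[
\|\si^{\theta'}(Y^{\theta'})-\si^\theta(Y^{\theta'})\|^2\le C\beta n^2|\theta-\theta'|^2 .
\]
The claim now follows from \eqref{hess} and the lattice symmetries.

(d) Write $\si=\si^\theta$, $Y=Y^{\theta'}$ and $P'=1-P$. By \eqref{parts}, and omitting $\ph$,
\[
\EE J_t(P\si,PY)=-\EE J_t(P'\si,P'(Y-m_\rho))-\EE J_t(\si,m_\rho)+\EE J_t(\si,Pm_\rho).
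\]
The sum of the first terms is bounded by (b) and the Poincar\'e inequality. The other
two sums are bounded by (a) and \eqref{BL}. \hfill$\square$

\subsection{Free energy of a complex: Lemma \ref{free}}\label{secfree}

We may assume that $\Omega$ has positive measure. Let $X$ have density proportional to
$1_\Omega e^{-H_k^-}$. Let $y:=\EE X$, which lies in the cell, and $u:=X-y$. All block
averages of $u$ are at most $C\beta^{-1/2}$. As $\pi_k\sum_t\det\nabla X_t=\log Z_k$, we
have to bound from below
\[
\mathcal F:=\EE\Big[H_k^-(X)+\pi_k\sum_t\det\nabla X_t\Big]-\Ent u .
\]

\emph{Step 1: Localisation.} Normalise the functions $\min(1,(2-d(\cdot,q)/\rho(q))_+)$ to a
partition of unity $\ph^q$. It is $C/\rho(q)$-Lipschitz. Generate $u$ by a Knothe map
from noise on $V$. Split $\mathcal F=\sum_q\mathcal F_q$ by giving the terms of a triangle
the weight $\ph_t^q$, and the terms $v_j(a)$, $\log\kappa$ and $s_a$ of a vertex the weight
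$\ph_a^q$. Let $d_t:=\dist(\nabla y_t,\ell_k\SO)$.

If $q$ is small, then $|u|\le C\beta^{-1/2}$ near $q$, and $s_a\le0$ there. By \eqref{coer}
and Lemma \ref{inv},
\begin{equation}\label{small}
\mathcal F_q\ge c\beta\textstyle\sum_t\ph_t^qd_t^2-CL .
\end{equation}
Only small $q$ give weight to triangles that meet $S_0$.

Let $q$ be large and $\rho=\rho(q)$. By rigidity there is an angle $\theta_q$ such that
$\bar G:=\nabla y-\ell_ke^{i\theta_q}$ satisfies $\|\bar G\|^2_{B(q,50\rho)}\le Ce_q$.
Identify $B(q,100\rho)$ with a hexagon in $\LL_n$. Let $Y^q$ be the field $Y^{\theta_q}$
generated by the noise of $V$ on $B(q,40\rho)$ and by fresh noise elsewhere. Let $\si^q$ be
its stress. Let $\hat Y^q$ and $\hat\si^q$ be their conditional expectations given the noise
on $V$. Set
\[
D_q:=\|\nabla(u-\hat Y^q)\|^2_{B(q,7\rho)},\qquad h_q:=\rho^{-2}\|u-\hat Y^q\|^2_{B(q,5\rho)} .
\]
By Lemma \ref{ideal}(a) and \eqref{BL}, the block averages of $\hat Y^q$ have variance at most
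$C_\delta/\beta$. The Poincar\'e inequality on blocks gives
\begin{equation}\label{hq}
h_q\le C\delta^2D_q+C_\delta/\beta .
\end{equation}
Let $q'$ be large and within $10\rho$ of $q$. In the coordinates of $q$ we have
$\rho^2|\theta_q-\theta_{q'}|^2\le C(e_q+e_{q'})$. So Lemma \ref{ideal}(b) and (c) give
\begin{equation}\label{overlap}
\beta\|\nabla(\hat Y^q-\hat Y^{q'})\|^2_{B(q,7\rho)}
+\beta^{-1}\|\hat\si^q-\hat\si^{q'}\|^2_{B(q,7\rho)}\le C(1+e_q+e_{q'}).
\end{equation}

\emph{Step 2: One ball.} We drop the index $q$. Write $\nabla X=F+\bar G+G$, where
$F=\ell_ke^{i\theta}+\nabla Y$ and $G=\nabla(u-Y)$. Note that $\EE G=0$. Let
$\tilde w:=w+\beta^{-1}\pi_k\det$. By \eqref{conv}, on each triangle
\[
\tilde w(F+\bar G+G)\ge\tilde w(F+\bar G)+D\tilde w(F+\bar G)\cdot G+c|G|^2-\tfrac{c_0}2\det G .
\]
We have $\EE|F-e^{i\theta}|^2=o(1)$, and $D^2w$ is bounded and uniformly continuous. Hence
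$D\tilde w(F+\bar G)-D\tilde w(F)$ is within $o(1)|\bar G|$ of a constant in $L^2$. For the
same reason
\[
\EE\big[\tilde w(F+\bar G)-\tilde w(F)-D\tilde w(F)\cdot\bar G\big]
=w(e^{i\theta}+\bar G)+o(1)|\bar G|^2\ge cd_t^2-o(1)|\bar G|^2 .
\]
Together these give
\[
\EE\tilde w(\nabla X)\ge\EE\big[\tilde w(F)+D\tilde w(F)\cdot(\bar G+G)
+c|G|^2-\tfrac{c_0}2\det G\big]+cd_t^2-o(1)|\bar G|^2 .
\]

Expand the terms $v_j(a)$ with $10R_j\le\rho$ to first order around $F$ as well. In the linear
term, replace the weight $\ph_a$ by the weight $\ph_t$ of the triangle in question; they differ
by at most $CR_j/\rho$. The remaining levels contribute at most $\rho^{-2}$ to each local energy
and to each $\si_t$. By $(I_k)$ and Lemma \ref{ideal}(b), all errors from the $v_j$ add up to at
most $C+C\|\bar G+G\|^2_{B(q,4\rho)}\le C(1+e_q+D_q)$.

The linear terms now sum to $\EE\sum_t\ph_t\si_t\cdot(\bar G+G)_t$. The part with $\bar G$
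vanishes by \eqref{zero}. By \eqref{parts} and \eqref{knothe}, the rest is at least
\[
\sum_a\ph_a(s_a-s_*)+\sum_t\EE J_t(\ph;\hat\si,u)-C(1+\beta h_q),
\]
where the last term bounds the contribution of $\bar Y$. The $s_a$ cancel those in
$\mathcal F_q$. The terms of order zero, together with $s_*$, give $-n^{-2}\sum_a\ph_a\ge-1$.
This follows from \eqref{zero} and $\sum_t\ph_t=2\sum_a\ph_a$.

Finally, $G$ is the sum of $\nabla(u-\hat Y)$ and of $\nabla(\hat Y-Y)$, which has conditional
mean zero. So $\EE|G|^2$ and $\EE\det G$ split accordingly, and the second parts are controlled
by Lemma \ref{ideal}(b). Integration by parts gives
$|\EE\sum_t\ph_t\det\nabla(u-\hat Y)_t|\le C\sqrt{h_qD_q}$. Using \eqref{hq}, we arrive at
\begin{equation}\label{large}
\begin{split}
\mathcal F_q\ge{}&c\beta\sum_t\ph_t^q\big(d_t^2+\EE|\nabla(u-\hat Y^q)_t|^2\big)
+\sum_t\EE J_t(\ph^q;\hat\si^q,u)\\
&-(C\delta+o(1))\beta D_q-o(1)\beta e_q-C_\delta .
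\end{split}
\end{equation}

\emph{Step 3: Summation.} At most $CQ$ triangles meet the support of some $\ph^q$ with small $q$.
For them $\EE|J_t|\le C$. For every other triangle choose $q'=q'(t)$ with $\ph_t^{q'}>0$. On such
a triangle the $\ph^q$ with large $q$ sum to one. Therefore
\[
\sum_qJ_t(\ph^q;\hat\si^q,u)=\sum_qJ_t(\ph^q;\hat\si^q-\hat\si^{q'},u-\hat Y^{q'})
+\sum_qJ_t(\ph^q;\hat\si^q,\hat Y^{q'}).
\]
Fix $q$ and $q'$, and sum over the triangles with $q'(t)=q'$. By \eqref{overlap}, the first term
contributes at most $C(1+e_q+e_{q'}+\beta h_{q'})$ in modulus. The expectation of the second
term does not change if both fields are conditioned on the noise in
$B(q,40\rho(q))\cap B(q',40\rho(q'))$. So it contributes at most $C$, by Lemma \ref{ideal}(d).
Moreover, \eqref{overlap} implies
\[
\sum_qD_q\le C\sum_{q,t}\ph_t^q\,\EE|\nabla(u-\hat Y^q)_t|^2+C\beta^{-1}(Q+E(y)).
\]
We add \eqref{small} and \eqref{large} and fix $\delta$ small. The result is
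\begin{equation}\label{F}
\mathcal F\ge c\beta\Big(E(y)+\sum_qD_q\Big)-CLQ .
\end{equation}

\emph{Step 4: The spacings.} The proof of \eqref{F} did not use the shape of the torus. Let
$j_0<i\le k$ and $\{l,l'\}=\{i-1,i\}$. Apply \eqref{F} at level $l$ to the complex $\LL_{n_{l'}}$
and its standard class of placements in $\TT_{l'}$. Here $Q\le C$, and
$E(y)\ge cn_i^2(\ell_l-\ell_{l'})^2$ by rigidity. Also $|H_l-H_{l'}|\le1$. We sum over cells as
in the proof of Lemma \ref{count} and obtain
\[
2n_{l'}^2\ell_{l'}^2(\pi_{l'}-\pi_l)\le-c\beta n_i^2(\ell_i-\ell_{i-1})^2+C\log n_i .
\]
Divide by $2n_{l'}^2\ell_{l'}^2$ and add the two cases. This gives
$\beta n_i^2(\ell_i-\ell_{i-1})^2\le C\log n_i$. Summing over $i\ge j$ we find
\begin{equation}\label{spacing}
\beta R_j^2(\ell_k-\ell_{j-1})^2\le C\log R_j .
\end{equation}

\emph{Step 5: Strained rings.} Consider one of the given rings, with $R=R_j$. Its part $A(3R,6R)$
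is covered by boundedly many balls $B(q,\rho(q))$, with $\rho(q)$ comparable to $R$. On each of
them write $X=y+(u-\hat Y^q)+\hat Y^q$. By Lemma \ref{ideal}(a) and \eqref{BL},
$\EE|\hat Y_a^q|^2\le C\beta^{-1}\log R$. Approximate $y$ on $A(3R,6R)$ by rigidity. Then
\eqref{strained}, \eqref{hq} and \eqref{spacing} give
\[
L^2\log R\le C\beta\textstyle\sum_q(e_q+D_q)+C\log R,
\]
where the sum runs over these $q$. As $\log R\ge L^2$, we get $\beta\sum_q(e_q+D_q)\ge cL^4$.
Each $q$ is used for boundedly many rings. Inserting this into \eqref{F} proves the lemma.

\subsection{Imperfect complexes: Lemma \ref{peierls}}

Consider a plain $j$-island, and let $R=R_j$. Let $\mathcal I$ be the set of full $j$-rings whose
filling meets it. These rings lie within distance $21R$ of the island, surround all of it, and are
pairwise incompatible. They include the translates of $A(R,10R)$ by vectors in $\La_{0.9R}$, so
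$|\mathcal I|\ge R^2$.

Extend the annulus around the island to a triangulation of the plane, by attaching the exterior of
$\La_{200R}$. If we replace the filling of some $\iota\in\mathcal I$ by $\La_R$, all degrees become
six, and we get $\LL$. So this triangulation is also the extension of $\iota$. Hence
$n(\iota)=|\mathcal I|$ for every $\iota\in\mathcal I$.

A full ring is incompatible with at most $CR^4$ empty rings. So the island contributes to
\eqref{theta} the factor $1-\sum_{\iota\in\mathcal I}\chi_\iota(1+O(R^{4-M}))$. Its modulus is at most
\begin{equation}\label{island}
e^{-L^4}+|\mathcal I|^{-1}\textstyle\sum_{\iota\in\mathcal I}1\{\iota\text{ is strained}\}.
\end{equation}
The rest of $\Theta_j^s$ is at most $(4R_j^{-M})^{|S_j|}\exp(2\sum_\iota\chi_\iota)$ in modulus. Here
$\sum_\iota\chi_\iota\le CR_j^{-2}\#\{a:d(a,S)\le21R_j\}$, and the sum of this over $j$ is at most $CQ$.
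By \eqref{schwarz} and Lemma \ref{geom}, the dependence of the other factors on $s$ and the factor
$|V|$ cost at most $Cn_k^2e^{CE}$.

Fix a complex and a cell. Let $E$ be as in Lemma \ref{free}, and let $N$ be the number of plain
islands, summed over all levels. Expand the product of the factors \eqref{island}, and apply Lemmas
\ref{base}(c) and \ref{free}. The cell contributes at most $n_k^CZ_ke^{-\Gamma+CLQ}$, where
\[
\Gamma:=c\beta(E+|S_0|)+cL^4N+\sum_{j>j_0}|S_j|(M\log R_j-2).
\]
A mark of level $j$ prevents at most $j$ islands from being plain. So Lemma \ref{geom} gives
\[
LQ\le CL\Big(1+E+L^2|S|+N+\sum_jj|S_j|\Big)\le CL+o(1)\Gamma .
\]
By Lemma \ref{count}, the weighted number of triples with $\Gamma\le m$ is at most $n_k^Ce^{o(1)m}$.
The levels of the marks have sum at most $m/M$, so they can be chosen in at most $2^{m/M}$ ways
once $S_0$ is chosen, which is possible in $2^{|S|}\le e^{o(1)m}$ ways. It therefore suffices to show
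that $\Gamma\ge1.9M\log R_k$ for every imperfect term of nonzero weight.

Suppose $S\ne\emptyset$. Let $J$ be the highest level of a mark, or $J=j_0$ if $S=S_0$. In the first
case $|S_J|\ge2$, since $m(S_J)\ne0$. In both cases $\Gamma\ge2M\log R_J-4$. All islands of levels
above $J$ are plain, so Lemma \ref{geom} gives
\[
M(k-J)\le M\big(N+C(E+|S|)\big)\le o(1)\Gamma .
\]
These two bounds imply the claim.

Suppose $S=\emptyset$, and let $F$ be the affine gradient. By \eqref{conv} the affine map minimises
$\sum_tw(\nabla y_t/\ell_k)$. So \eqref{coer} gives $E\ge c|V|\dist^2(F,\ell_k\SO)$. As
$|V|\det F=n_k^2\ell_k^2$ and the class is not perfect, $E\ge cn_k$. This implies the claim as well.

\subsection{The inductive step: Lemma \ref{step}}

Let $R=R_{k+1}$, $n=n_k$ and $|s|<10^{-4}R^{-2}$. By \eqref{schwarz}, the logarithm of
$W^{\emptyset,s}/W^{\emptyset,0}$ has modulus at most $\frac15$. So the denominator in \eqref{zeta} has
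modulus at least $\frac12\int W^{\emptyset,0}$. Holomorphy and the symmetries follow from the
definition. We will show that
\begin{equation}\label{abs}
\sum_{\gamma\ne\emptyset}\int\chi|W^{\gamma,s}|\le\tfrac12R^{-M}\int W^{\emptyset,0}
\end{equation}
for all values of the outer positions, over which we do not integrate. The idea is to exchange the
filling with the corresponding part of an ideal crystal.

Let $A:=A(3R,6R)$ and $\tau:=\beta^{-1}L^2\log R$. Let $g$ run over a grid of rigid motions of mesh
$(\beta R)^{-1}$, and put
\[
\Omega_g(\lambda):=\{x:R^{-2}\|x-g(\ell_k\cdot)\|_A^2\le\lambda\tau\}.
\]
The sets $\Omega_g(2)$ cover $\{\chi\ne0\}$, and each $x$ lies in at most $R^C$ of the sets $\Omega_g(4)$.

Fix $g$ and $\gamma$. Let $X\in\Omega_g(2)$ be a configuration with filling $\gamma$. Let
$Y\in\Omega_g(2)$ be such that $Y-g(\ell_k\cdot)$ is a function on $\LL_n$. The integral of
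$e^{-H_k(Y)}$ over these $Y$ is at least $Z_k/2$. To see this, insert the factor $e^{-\beta|m|^2}$,
where $m$ is the mean of $Y-g(\ell_k\cdot)$ over $A$. The total mass becomes $Z_k$, and by \eqref{BL}
the quantity defining $\Omega_g$ has mean at most $C\beta^{-1}\log R$.

Let $\ph=\sin^2\vartheta$, where $\vartheta$ is $C/R$-Lipschitz, $\ph=1$ up to radius $4R$, and $\ph=0$
from radius $5R$ on. Set
\[
X':=(1-\ph)X+\ph Y,\qquad Y':=\ph X+(1-\ph)Y .
\]
Then $X'$ has the empty filling and the outer positions of $X$. The map $Y'$ is a lifted placement, in
a rotated copy of $\TT_k$, of the complex $\T_\gamma$ obtained by inserting $\gamma$ into $\LL_n$. Both
lie in $\Omega_g(4)$.

Factors that depend only on vertices with $\ph=1$, or only on vertices with $\ph=0$, are the same for
$(X,Y)$ and for $(X',Y')$. The dependence on $s$ outside $\gamma$ costs a bounded factor. With $D=X-Y$,
the remaining energy increases by $-\mathsf B[\ph D,(1-\ph)D]$, where $\mathsf B$ is an average of
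Hessians of $H_k$. For $\xi=\sin\vartheta\cos\vartheta$ we have
\[
\mathsf B[\ph D,(1-\ph)D]=\mathsf B[\xi D,\xi D]
+\tfrac12\sum_{a,b}\sin^2(\vartheta_a-\vartheta_b)\,D_a\cdot\mathsf B_{ab}D_b .
\]
By \eqref{hess} this is at least $-C\beta R^{-2}\|D\|_A^2\ge-C\beta\tau$. Therefore
\[
|W^{\gamma,s}(X)|\,e^{-H_k(Y)}\le R^{CL^2}\,W^{\emptyset,0}(X')\,|W_k^s(\T_\gamma,Y')| .
\]

Apply Lemma \ref{transport}(b) to the positions on $A$. The other positions are only exchanged or kept,
and we integrate over them directly. Distinct lifts in $\Omega_g(4)$ give distinct placements, and
rotating the torus only changes $\omega$. When we sum over $\gamma$, each complex occurs at most
$C|V|/|\mathrm{Aut}|$ times, since the ring is determined by a directed edge. We use Lemma
\ref{peierls} and then sum over $g$. The left side of \eqref{abs} is at most
\[
R^{CL^2}R_k^{-4M/3}\int W^{\emptyset,0}.
\]
As $M=L^3$ and $R=1000R_k$, this proves \eqref{abs}.

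It remains to bound the derivatives for $s=0$. Fix $\gamma$ and the inner positions. As a function of
the outer positions $x$, the ratio $\chi W^{\gamma,0}/\int W^{\emptyset,0}$ is a constant times a positive
function $\Phi(x)$. The Hessian of $\log\Phi$ has norm at most $C\beta R^2$, by \eqref{hess} and, for the
denominator, the Brascamp--Lieb inequality. So for a unit vector $v$ and $h=(\beta R^2)^{-1/2}$,
\[
\Phi(x\pm hv)\ge c\,\Phi(x)\exp(\pm h\,\partial_v\log\Phi(x)).
\]
Consequently $|\partial_v\Phi|+|\partial_v^2\Phi|\le C\beta R^2(\Phi(x+hv)+\Phi(x-hv))$. We differentiate
under the integral, which has Gaussian tails, and apply \eqref{abs} at $x\pm hv$. The first two
derivatives of $\zeta_{k+1}^0$ are thus at most $C\beta R^{2-M}\le R^{5-M}$. This proves $(I_{k+1})$.

\end{document}
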